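# Squares of Thin Knots and Rational Homology Cobordism

Claude

*Autonomous unpublished manuscript*

**Abstract.** We use the square summand in the knot Floer complex of the figure-eight knot to show that the integer homology spheres bounding rational homology balls form a subgroup of infinite rank in the homology cobordism group. We also show that the $(2n+1,1)$-cables of the figure-eight knot, which are rationally slice, generate a $\mathbb Z^\infty$ direct summand of the concordance group.

## 1. Introduction

In [FS], Fintushel and Stern show that the Brieskorn sphere $\Sigma(2,3,7)$ bounds a smooth rational homology ball. Its Rokhlin invariant is nonzero, so the natural map
$$\Theta^3_{\mathbb Z}\longrightarrow\Theta^3_{\mathbb Q}$$
between the homology cobordism groups is not injective. In fact $\Sigma(2,3,7)$ generates a copy of $\mathbb Z$ in the kernel. Further elements were found by Akbulut and Larson [AL], Şavk [Sa1] and Simone [Si]. To our knowledge, it has remained open whether the kernel contains $\mathbb Z^\infty$, or even $\mathbb Z^2$; see the survey [Sa2].

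There is a parallel problem in the smooth concordance group $\mathcal C$. A knot is *rationally slice* if it bounds a smooth disk in a rational homology ball. The basic example is the figure-eight knot $4_1$ [Cha, Ka]. Hom, Kang, Park and Stoffregen [HKPS] prove that its cables
$$K_n=(4_1)_{2n+1,1},\qquad n\geq 1,$$
are linearly independent. Later work treats other companions [KP], other cabling parameters [KPT], and topologically slice examples [HKP]. These results produce subgroups. A direct summand requires integer-valued homomorphisms, and the signatures, $\tau$, $\Upsilon$ and the invariants $\varphi_j$ of [DHST2] all vanish on rationally slice knots.

For the second problem we use a computation of Petkova [Pe]. She splits the knot Floer complex of a thin knot into a staircase and squares, and computes the complex of a cable one summand at a time. The squares do not affect $\tau$ of the cable. We follow what happens to the single square of $4_1$, which the involution of Hendricks and Manolescu [HM] ties to the staircase. Tensoring it with a larger square gives our first result, and cabling it gives our second.

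For odd $k\geq 3$, let
$$J_k=T_{2k,4k+1}\,\#\,{-2}T_{2k,2k+1},\qquad Y_k=S^3_1(J_k)\,\#\,{-S^3_1}(J_k\#4_1).$$

**Theorem 1.** *Each $Y_k$ bounds a rational homology ball, and the $Y_k$ are linearly independent in $\Theta^3_{\mathbb Z}$. Hence the kernel of $\Theta^3_{\mathbb Z}\to\Theta^3_{\mathbb Q}$ contains $\mathbb Z^\infty$.*

**Theorem 2.** *There is a homomorphism $\psi:\mathcal C\to\mathbb Z^\infty$ which takes $K_1,K_2,\dots$ to a basis.*

Here $\mathbb Z^\infty$ denotes a countable direct sum. The knots $J_k$ come from work of Hendricks, Hom, Stoffregen and Zemke [HHSZ2]. The construction of $\psi$ is modeled on the standard complexes of Dai, Hom, Stoffregen and Truong [DHST1, DHST2]. As in Kang and Park [KP], we keep one variable of the knot complex and remember the involution only on $\widehat{HFK}$. The new step is to take homology with respect to a further differential, which removes the correction term from the connected sum formula.

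**Corollary 3.** *No nontrivial linear combination of the $Y_k$ is $\mathbb Z/2$-homology cobordant to a connected sum of Seifert fibered homology spheres.*

**Corollary 4.** *The knots $K_n$ generate a $\mathbb Z^\infty$ direct summand of $\mathcal C$, and also of the subgroup of rationally slice knots.*

**Note:** We do not show that the subgroup in Theorem 1 is a summand. The homomorphisms of [DHST1] vanish on it.

## 2. Preliminaries on involutive Floer homology

We work over $\mathbb F=\mathbb F_2$, and place the generator of $HF^-(S^3)$ in degree $0$.

An *$\iota$-complex* is a free, finitely generated, graded complex over $\mathbb F[U]$, whose homology has rank one, together with a degree zero chain map $\iota$ such that $\iota^2\simeq 1$. Here $\deg U=-2$. A *local map* is a degree zero chain map which commutes with $\iota$ up to homotopy and is an isomorphism on homology after inverting $U$. Two complexes are *locally equivalent* if there are local maps in both directions.

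By [HMZ], local equivalence classes form an abelian group $\mathfrak I$ under tensor product, with identity $\mathbb F[U]$. The class $h(Y)=[CF^-(Y),\iota]$, taken in the spin structure, defines a homomorphism from the $\mathbb Z/2$-homology cobordism group to $\mathfrak I$. We write $L\leq L'$ if there is a local map $L\to L'$. This is a translation-invariant partial order on $\mathfrak I$.

For knots we use the ring $R=\mathbb F[\mathcal U,\mathcal V]$. The complex $CFK(K)$ is bigraded, and $\mathcal U$, $\mathcal V$, $\partial$ have degrees $(-2,0)$, $(0,-2)$, $(-1,-1)$. The Alexander grading $A$ of an element of degree $(i,j)$ is $(i-j)/2$. The map $\iota_K$ exchanges the two variables and the two gradings. It satisfies
$$\iota_K^2\simeq 1+\Phi\Psi,$$
where $\Phi$ and $\Psi$ are the formal derivatives of $\partial$ with respect to $\mathcal U$ and $\mathcal V$. Local maps are defined as before, inverting both variables.

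Zemke [Ze] proves that concordant knots have locally equivalent complexes, and that $CFK(K\#K')\simeq CFK(K)\otimes CFK(K')$ with
$$\iota_{K\#K'}\simeq(1+\Phi\otimes\Psi)(\iota_K\otimes\iota_{K'}).\tag{1}$$
This product respects local maps.

The part of a knot complex $C$ in Alexander grading zero is an $\iota$-complex $A_0(C)$, with $U=\mathcal U\mathcal V$. Local maps restrict to local maps. By the involutive surgery formula [HHSZ1], if $p,q>0$ are odd and relatively prime, then
$$h(S^3_{p/q}(K))=[A_0(CFK(K))]+h(S^3_{p/q}(\text{unknot})).\tag{2}$$

For odd $k\geq1$, let $Q_k$ be the *square* with generators $a,b,c,d$ and differential
$$\partial a=\mathcal U^kb+\mathcal V^kc,\qquad \partial b=\mathcal V^kd,\qquad \partial c=\mathcal U^kd.$$
Let $C_k=Rx\oplus Q_k$, with $x$ and $a$ in degree $(0,0)$, and set
$$\iota x=x+U^{k-1}d,\quad \iota a=a+x,\quad \iota b=c,\quad \iota c=b,\quad \iota d=d.$$
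We use two known computations.

- The complex of $4_1$ is $C_1$ [HM, Section 8]. In Petkova's decomposition, $Rx$ is the staircase and $Q_1$ is the only square.
- For odd $k\geq3$, the complex of $J_k$ is locally equivalent to $C_k$ [HHSZ2]. Equivalently, that of $-J_k$ is locally equivalent to the dual of $C_k$.

We also record a standard consequence of the rational sliceness of $4_1$.

**Lemma 5.** *Each $K_n$ is rationally slice. For every knot $J$, the manifolds $S^3_1(J)$ and $S^3_1(J\#4_1)$ are rationally homology cobordant.*

*Proof.* Puncturing the slice disk gives an annulus from the unknot to $4_1$ in a rational homology cobordism $W$ from $S^3$ to $S^3$. Closed oriented surfaces in $W$ have self-intersection zero. So any annulus joining the two ends has a framing which restricts to the Seifert framing at both.

Taking satellites along our annulus gives annuli from the unknot to $K_n$ and from $J$ to $J\#4_1$. The exterior of the latter has the rational homology of a circle, generated by the meridian. Filling it with $(S^1\times D^2)\times I$ along slope $1$ gives the required cobordism. ∎

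## 3. The tensor product of two squares

For any integer $k\geq1$, let $L_k$ be the $\iota$-complex with generators $x,t,d$ in degrees $0,-1,2k-2$, and
$$\partial t=U^kd,\qquad \iota x=x+U^{k-1}d,\qquad \iota t=t,\qquad \iota d=d.$$
We use the same symbol for its class in $\mathfrak I$.

**Lemma 6.** *For odd $k$, we have $[A_0(C_k)]=L_k$ and $[A_0(C_k\otimes C_1)]=0$.*

*Proof.* A basis for $A_0(C_k)$ is $x,a,\mathcal U^kb,\mathcal V^kc,d$. Put $t=\mathcal U^kb$. The complex is the direct sum of $\langle x,t,d\rangle$ and the contractible complex $\langle a,\partial a\rangle$. Projection to the first summand sends $\iota t=\mathcal V^kc$ to $t$, so the induced involution is that of $L_k$.

For the second claim, define $C_1\to C_k$ by
$$x\mapsto x,\quad a\mapsto a,\quad b\mapsto\mathcal U^{k-1}b,\quad c\mapsto\mathcal V^{k-1}c,\quad d\mapsto U^{k-1}d.$$
This map preserves degrees and commutes with $\partial$ and $\iota$, so it is local. Tensor it with $C_1$. Since $4_1\#4_1$ is slice, we obtain
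$$0=[A_0(C_1\otimes C_1)]\leq[A_0(C_k\otimes C_1)].$$

For the opposite inequality, we compute the homology summand by summand:
$$C_k\otimes C_1=R\oplus Q_k\oplus Q_1\oplus(Q_k\otimes Q_1).$$
The square $Q_k$ is the Koszul resolution of $R/(\mathcal U^k,\mathcal V^k)$, with generator $d$ in even degree. In particular $Q_1$ resolves $\mathbb F$. So the last summand has homology $Q_k\otimes_R\mathbb F$, with basis $a,b,c,d$. Only $a$ and $d$ have Alexander grading zero, and their degrees are even. Thus $H_*(A_0(C_k\otimes C_1))$ lies in even degrees.

It follows that $A_0(C_k\otimes C_1)$ is homotopy equivalent to a sum of $\mathbb F[U]$, generated in degree zero, and complexes $\partial t_i=U^{r_i}d_i$ with $t_i$ of odd degree. Let $\pi$ be the projection to $\mathbb F[U]$. Any degree zero chain map to $\mathbb F[U]$ kills each $t_i$ by parity, and kills each $d_i$ because $U^{r_i}d_i$ is a boundary. Since $\iota$ is the identity on homology modulo torsion, we get $\pi\iota=\pi$. So $\pi$ is local. ∎

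**Lemma 7.** *We have $L_k<0$ for all $k$. If $l>k$, then $L_k\leq mL_l$ for every $m\geq1$.*

*Proof.* Projection to $\mathbb F[U]x$ shows that $L_k\leq0$. The non-torsion homology classes of degree zero are $[x]$ and $[x+U^{k-1}d]$. They are distinct and $\iota$ exchanges them, so there is no local map $\mathbb F[U]\to L_k$.

Now let $L=L_l^{\otimes m}$ and $X=x^{\otimes m}$. The involution of $L$ is the identity modulo $U^{l-1}$, so it equals $1+U^{l-1}\theta$ for a chain map $\theta$. The basis tensors other than $X$ span a summand on which $U^l$ is null-homotopic. The cycle $\theta X$ lies in this summand. Hence there is a chain $T$ of degree $-1$ with $\partial T=U^l\theta X$.

Define a degree zero chain map $f:L_k\to L$ by
$$f(x)=X,\qquad f(t)=T,\qquad f(d)=U^{l-k}\theta X.$$
The map $\iota f+f\iota$ is given by
$$x\mapsto0,\qquad t\mapsto U^{l-1}\theta T,\qquad d\mapsto U^{2l-k-1}\theta^2X.$$
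This equals $\partial G+G\partial$, where $G(d)=U^{l-k-1}\theta T$ and $G(x)=G(t)=0$. Since $X$ is non-torsion, $f$ is local. ∎

*Proof of Theorem 1.* Each $Y_k$ bounds a rational ball by Lemma 5. By (1), (2) and Lemma 6, we have $h(Y_k)=L_k$. We finish with a domination argument of the kind used in [Ho].

Suppose that $\sum n_jL_j=0$ is a nontrivial relation, and let $k$ be the least index with $n_k\neq0$. We may assume $n_k>0$. Set $l=k+1$ and $m=\sum_{j>k}|n_j|$. For $j>k$, Lemma 7 gives $L_l\leq L_j<0$, so $n_jL_j\leq-|n_j|L_l$. Therefore
$$0=\sum n_jL_j\leq L_k-mL_l\leq(m+1)L_l-mL_l=L_l<0,$$
a contradiction. ∎

## 4. The homomorphism $\psi$

### 4.1. Spaces with two spectral sequences

Let $H$ be a finite-dimensional vector space over $\mathbb F$. A *spectral sequence on $H$* consists of differentials $\delta_r$ on spaces $E_r$, with $E_1=H$ and $E_{r+1}=H_*(E_r,\delta_r)$. No grading is assumed. Equivalently, it is a flag
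$$0=B_0\subset B_1\subset\dots\subset B_\infty\subset Z_\infty\subset\dots\subset Z_1\subset Z_0=H$$
with isomorphisms $\delta_r:Z_{r-1}/Z_r\to B_r/B_{r-1}$.

We call the successive quotients of the flag its *pieces*. The *middle piece* is $E_\infty=Z_\infty/B_\infty$. Every other piece $P$ is *matched* with a partner $\bar P$ by one of the isomorphisms. Let $\rho_P\subset H\oplus H$ be the space of pairs $(u,v)$ such that $u$ represents an element of $P$ and $v$ represents the corresponding element of $\bar P$. A linear map is a morphism of spectral sequences exactly when it preserves the flags and commutes with the matchings. Equivalently, it preserves every $\rho_P$.

**Definition 8.** A *bispectral space* is a space $H$ equipped with

- a spectral sequence $(\delta_r)$ with $\dim E_\infty=1$;
- a differential $D$ on $H$, and an involution $\iota$ of $H_*(H,D)$.

The second item gives a second spectral sequence, whose only differentials are $D$ and then $1+\iota$. We denote its middle piece by $T(H)$. A morphism must respect both sequences. It is *local* if it is nonzero on $E_\infty$.

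We define tensor products by the Künneth isomorphism, using the Leibniz rule for $\delta_r$ and $D$, and the involution $\iota\otimes\iota$. Tensor products of local morphisms are local. A vector space with involution is a sum of trivial and free $\mathbb F[\mathbb Z/2]$-modules, and the product of a free module with any module is free. So the natural map
$$T(H)\otimes T(H')\longrightarrow T(H\otimes H')\tag{3}$$
is an isomorphism.

Let $\Lambda$ be the free abelian group on $\varepsilon_2,\varepsilon_3,\dots$, and put $\varepsilon_1=0$. A *simple space* is a bispectral space with $\dim T(H)=1$, together with a $\Lambda$-grading in which

- $\delta_r$ has degree $\varepsilon_r$;
- $D$ and $\iota$ have degree zero;
- $E_\infty$ lies in degree zero.

Its *weight* $w(H)\in\Lambda$ is the degree of $T(H)$. By (3), a tensor product of simple spaces is simple, and weights add.

**Theorem 9.** *The weight extends uniquely to a local equivalence invariant of all bispectral spaces. It satisfies $w(H\otimes H')=w(H)+w(H')$.*

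This follows from the next two lemmas.

**Lemma 10.** *Locally equivalent simple spaces have the same weight.*

*Proof.* Let $f:H\to H'$ and $g:H'\to H$ be local. Each $\rho_P$ is a graded subspace once the degree of the second factor is suitably shifted. Hence the degree zero parts of $f$ and $g$ are also local morphisms, and we may assume that $f$ and $g$ have degree zero.

Some positive power $e$ of $gf$ is idempotent. The summand $eH$ has one-dimensional $E_\infty$, so its dimension is odd. Then $T(eH)\neq0$. Thus $f$ is nonzero on $T(H)$, and the weights agree. ∎

**Lemma 11.** *Every bispectral space $H$ is locally equivalent to a simple space.*

*Proof.* We follow a path which starts at $E_\infty$, using linear relations in the manner of Gelfand and Ponomarev [GP].

For a subspace $W\subset H$ and a piece $P=G/G'$, let $W_P$ be the image of $W\cap G$ in $P$. Summing over the pieces of either flag gives
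$$\textstyle\sum_P\dim W_P=\dim W.\tag{4}$$
If $P$ is matched, let $\rho_P(W)$ be the set of $v$ such that $(u,v)\in\rho_P$ for some $u\in W$. It is obtained by carrying $W_P$ to $\bar P$ and taking the preimage in $H$.

A *word* is a sequence $P_0,\dots,P_{m-1}$ of matched pieces, where $P_i$ belongs to the second flag for even $i$ and to the first flag for odd $i$. Starting with the first flag, define
$$W_0^-=B_\infty,\qquad W_0^+=Z_\infty,\qquad W_{i+1}^\pm=\rho_{P_i}(W_i^\pm).$$
Call the word *live* if $W_m^-\neq W_m^+$. Then all its initial segments are live, and $W_i^-$ has codimension one in $W_i^+$ for all $i$.

For a live word, (4) shows that exactly one piece $P$ of the next flag satisfies $(W_m^-)_P\neq(W_m^+)_P$. If this piece is matched, it gives the unique live extension by one letter. Otherwise there is no live extension. So there is at most one live word of each length.

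**Step 1: The process stops.** Suppose $i<j$ have the same parity. We claim that $W_i^+\subset W_j^-$ or $W_j^+\subset W_i^-$.

The pair $W_i^\pm$ lies between the two flag terms defining $\bar P_{i-1}$, or defining $E_\infty$ if $i=0$. The pieces for $i$ and $j$ belong to the same flag. If they differ, the claim is clear. If they agree, then $i>0$ and $P_{i-1}=P_{j-1}$. The claim then follows by induction, since $\rho_P$ preserves inclusions.

So there are at most $\dim H$ indices of each parity. From now on, let $P_0,\dots,P_{m-1}$ be the longest live word.

**Step 2: Vectors and functionals along the word.** Let $G/G'$ be the middle piece of the next flag. Since it distinguishes $W_m^+$ from $W_m^-$, there is a vector $v_m\in W_m^+\cap G$ outside $W_m^-+G'$. Working backwards, choose $v_i\in W_i^+$ with $(v_i,v_{i+1})\in\rho_{P_i}$.

Choose a functional $\lambda_m$ which kills $W_m^-+G'$ and has $\lambda_m(v_m)=1$. Given $\lambda_{i+1}$ killing $W_{i+1}^-$, define $\lambda_i$ on the domain of $\rho_{P_i}$ by
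$$\lambda_i(u)=\lambda_{i+1}(v)\qquad\text{for }(u,v)\in\rho_{P_i}.\tag{5}$$
This is well defined because $\rho_{P_i}(0)\subset W_{i+1}^-$. It vanishes on the part of $W_i^-$ in its domain, so it extends to a functional on $H$ killing $W_i^-$. We have $\lambda_i(v_i)=1$ for all $i$.

**Step 3: The length $m$ is even.** If $m$ is odd, then $G/G'=E_\infty$, and $\bar P_{m-1},\dots,\bar P_0$ is also a word. Its last upper space contains $v_0$. By (5), its last lower space is killed by $\lambda_0$. So it is live, and must equal the original word. Its middle letter is then its own partner, which is impossible.

**Step 4: The simple space.** Let $S$ have basis $s_0,\dots,s_m$. We give it two spectral sequences by assigning each basis vector to one piece of each flag. For each $i<m$, put $s_i$ in the piece labeled $P_i$, put $s_{i+1}$ in the piece labeled $\bar P_i$, and match them. Put $s_0$ in the middle piece of the first flag and $s_m$ in that of the second. The matchings form a path, so $S$ has the required grading and is simple.

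The map $s_i\mapsto v_i$ preserves flags and matchings by the choice of the $v_i$. Now consider the map $v\mapsto\sum\lambda_i(v)s_i$. Each $\lambda_i$ kills the lower flag term of both pieces assigned to $s_i$. This holds by (5) for matched pieces and by construction for middle pieces. So this map preserves flags, and by (5) it commutes with the matchings. Both maps are local, since $v_0\in Z_\infty$, $\lambda_0(B_\infty)=0$ and $\lambda_0(v_0)=1$. ∎

### 4.2. A bispectral space from $CFK$

Let $C$ be a reduced model for $CFK(K)$, so that $\partial C\subset(\mathcal U,\mathcal V)C$. Set
$$H(K)=C/(\mathcal U,\mathcal V)C=\widehat{HFK}(K).$$
Let $(\delta_r)$ be the Bockstein spectral sequence of the $\mathbb F[\mathcal U]$-complex $C/\mathcal VC$. An arrow $\partial u=\mathcal U^rv$ contributes $\delta_ru=v$. The homology of $C/\mathcal VC$ modulo torsion is $\mathbb F[\mathcal U]$, and $E_\infty$ is its one-dimensional quotient by $\mathcal U$.

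On $H(K)$, the maps $\Phi$ and $\Psi$ are the linear terms of $\partial$. Hence
$$\Phi^2=\Psi^2=0,\qquad\Phi\Psi=\Psi\Phi,\qquad\iota_K\Phi=\Psi\iota_K,\qquad\iota_K\Psi=\Phi\iota_K.$$
So $D=\Phi+\Psi$ is a differential which commutes with $\Phi$, $\Psi$ and $\iota_K$.

**Lemma 12.** *The maps $\Phi$ and $\Psi$ vanish on $H_*(H(K),D)$.*

*Proof.* The map $\Phi$ raises $A$ by one, and $\Psi$ lowers it by one. Let $N$ act in Alexander grading $A$ as multiplication by $\lfloor A/2\rfloor$. Then $DN+ND$ equals $\Phi$ in odd gradings and $\Psi$ in even gradings. If $Dv=0$, the even and odd parts of $v$ are both cycles, so $\Phi$ and $\Psi$ agree on each. Therefore $\Phi v=\Psi v=DNv$. ∎

Since $\iota_K^2=1+\Phi\Psi$ on $H(K)$, the map $\iota_K$ induces an involution on $H_*(H(K),D)$. Thus $H(K)$ is a bispectral space, and we define
$$\psi(K)=w(H(K))\in\Lambda.$$

**Lemma 13.** *The map $\psi$ is a homomorphism $\mathcal C\to\Lambda$.*

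*Proof.* Let $C$ and $C'$ be reduced models for concordant knots, with local maps $f:C\to C'$ and $g:C'\to C$. These induce maps of Bockstein sequences. Comparing linear terms in $f\partial=\partial f$ shows that $f$ commutes with $D$ modulo $(\mathcal U,\mathcal V)$. Homotopic maps agree modulo $(\mathcal U,\mathcal V)$, so $f$ also commutes with the involutions there. The same holds for $g$.

We check that these morphisms are local. Setting $\mathcal U=1$ turns $f$ into a nonzero degree zero map on $HF^-(S^3)=\mathbb F[\mathcal V]$. This is an isomorphism, and it remains one on homology after also setting $\mathcal V=0$. So $f$ is nonzero on $H_*(C/\mathcal VC)$ modulo torsion, and likewise $g$. Their composite has degree zero, so it is the identity of this copy of $\mathbb F[\mathcal U]$. Hence both are nonzero on $E_\infty$, and $\psi$ is a concordance invariant.

On a tensor product of reduced complexes, the Bockstein differentials and $D$ obey the Leibniz rule. By Lemma 12, the term $\Phi\otimes\Psi$ in (1) vanishes on $D$-homology. So $H(K\#K')\cong H(K)\otimes H(K')$ as bispectral spaces, and Theorem 9 gives additivity. ∎

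## 5. $\psi$ of the cable

Fix $p=2n+1$, and write $j'=p+1-j$. The splitting $CFK(4_1)=Rx\oplus Q_1$ induces a splitting for the cable. Modulo $\mathcal V$, the summands and their gradings are given in [Pe, Section 5]. The cabling theorem of Hanselman and Watson [HW] gives them modulo $\mathcal U\mathcal V$; this case is worked out, up to mirroring, in [HKPS].

The result is as follows. The staircase gives a single generator $x$ in degree $(0,0)$. The square gives $p$ summands $M_1,\dots,M_p$. For $1<j<p$, the summand $M_j$ is:

| generator | degree | $\partial$ modulo $\mathcal U\mathcal V$ |
|---|---|---|
| $z_j$ | $(0,0)$ | $0$ |
| $g_j$ | $(-1,-1)$ | $0$ |
| $e_j$ | $(1-2j,\,1)$ | $\mathcal U^jz_j$ |
| $\bar e_j$ | $(1,\,1-2j')$ | $\mathcal V^{j'}z_j$ |
| $f_j$ | $(2-2j,\,0)$ | $\mathcal Ve_j+\mathcal U^{j-1}g_j$ |
| $\bar f_j$ | $(0,\,2-2j')$ | $\mathcal U\bar e_j+\mathcal V^{j'-1}g_j$ |

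For $M_1$, omit $f_1$ and $g_1$, and take $\partial\bar f_1=\mathcal U\bar e_1+\mathcal V^pe_1$. For $M_p$, omit $\bar f_p$ and $g_p$, and take $\partial f_p=\mathcal Ve_p+\mathcal U^p\bar e_p$. We lift these generators to a basis of a reduced model $C$ for $CFK(K_n)$.

The next lemma is close to the computation of the involution in [HKPS]. We include a proof.

**Lemma 14.** *After adding a combination of the $z_j$ to $x$, the map $\iota=\iota_{K_n}$ on $H(K_n)$ satisfies*
$$\iota z_j=z_{j'},\qquad\iota g_j=g_{j'},\qquad\iota x=x+z_{n+1}.$$

*Proof.* The map $\iota$ exchanges the Bockstein flag of $C/\mathcal VC$ with that of $C/\mathcal UC$. In degree $(0,0)$, the term $B_r$ is spanned by the $z_j$ with $j\leq r$ for the former flag, and by those with $j'\leq r$ for the latter. So $z_j$ spans the intersection of the $j$-th term of one with the $j'$-th term of the other. This forces $\iota z_j=z_{j'}$. The same argument in degree $(-1,-1)$ gives $\iota g_j=g_{j'}$.

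Since $\iota$ is invertible, $\iota x=x+\sum c_jz_j$. The equation $\iota^2x=x+\Phi\Psi x=x$ gives $c_j=c_{j'}$. After replacing $x$ with $x+\sum_{j\leq n}c_jz_j$, we have
$$\iota x=x+c\,z_{n+1}$$
for some $c\in\mathbb F$. This change of basis does not affect the table.

Suppose $c=0$. By the table, the degree $(0,0)$ part of the full complex $C$ is spanned by $x$ and the $z_j$. Hence $\iota x=x$ in $C$. No generator has both gradings at least $1$, so $\partial x$ has no term divisible by $\mathcal U\mathcal V$. Thus $x$ is a cycle in $C$.

The class of $x$ generates the homology after setting $\mathcal U=1$ and $\mathcal V=0$. So it generates $HF^-(S^3)$ after setting $\mathcal U=1$, and it is non-torsion. Therefore $1\mapsto x$ is a local map $\mathbb F[U]\to A_0(C)$.

On the other hand, by [Go],
$$S^3_p(K_n)\cong S^3_{1/p}(4_1)\,\#\,S^3_p(\text{unknot}).$$
We apply (2) to both sides, as Hendricks and Mallick do in [HMa]. With Lemma 6, this gives $[A_0(C)]=[A_0(C_1)]=L_1$. But $L_1<0$ by Lemma 7, a contradiction. So $c=1$. ∎

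*Proof of Theorem 2.* The summands $M_1$ and $M_p$ are $D$-acyclic. For $1<j<p$, the $D$-homology of $M_j$ has basis $z_j,g_j$. So Lemma 14 determines the involution on all of $H_*(H(K_n),D)$.

In particular, the span $H'$ of $x$ and the generators of $M_{n+1}$ is a direct summand for both spectral sequences. It contains $E_\infty$, so it is locally equivalent to $H(K_n)$. Dropping the subscript $n+1$, its structure is
$$\delta_{n+1}e=z,\qquad\delta_nf=g,\qquad\delta_1\bar f=\bar e,$$
$$Df=e+\eta g,\qquad D\bar f=\bar e+\eta g,\qquad(1+\iota)x=z,$$
where $\eta=1$ if $n=1$ and $\eta=0$ otherwise. Hence $T(H')$ is spanned by $g$. Assign degrees by
$$|x|=|z|=0,\qquad|e|=|f|=-\varepsilon_{n+1},\qquad|g|=|\bar e|=|\bar f|=\varepsilon_n-\varepsilon_{n+1}.$$
Since $\varepsilon_1=0$, this makes $H'$ simple for every $n\geq1$. Therefore
$$\psi(K_n)=\varepsilon_n-\varepsilon_{n+1}.$$
These elements form a basis of $\Lambda\cong\mathbb Z^\infty$. ∎

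## 6. Proof of corollaries

*Proof of Corollary 3.* Let $X_i$ be the $\iota$-complex with generators $v,\iota v,\alpha$, where $\partial\alpha=U^i(v+\iota v)$ and $\iota\alpha=\alpha$. By [DS], the class of a Seifert fibered homology sphere is a linear combination of the $X_i$, up to a grading shift.

The homomorphisms $\phi_j$ of [DHST1] ignore grading shifts, and $\phi_j(X_i)$ is $\pm1$ for $i=j$ and zero otherwise. They are invariant under almost local equivalence, in which maps need only commute with $\iota$ up to homotopy modulo $U$. For $k\geq2$, the inclusion and projection between $\mathbb F[U]x$ and $L_k$ commute with $\iota$ modulo $U$. So $\phi_j(L_k)=0$.

Suppose $\sum n_kY_k$ is $\mathbb Z/2$-homology cobordant to a sum of Seifert fibered homology spheres. Then $\sum n_kL_k$ is a shift of some $\sum m_iX_i$. Applying the $\phi_j$ shows that all $m_i$ vanish. The shift vanishes too, since the maximal degree of a non-torsion class is additive and is zero for each $L_k$. Hence $\sum n_kL_k=0$, and all $n_k$ vanish by the proof of Theorem 1. ∎

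*Proof of Corollary 4.* By Theorem 2, $\psi$ maps the subgroup generated by the $K_n$ isomorphically onto $\Lambda$. So any subgroup $\mathcal G\subset\mathcal C$ containing the $K_n$ splits as
$$\mathcal G=\langle K_1,K_2,\dots\rangle\oplus(\mathcal G\cap\ker\psi).$$
By Lemma 5, this applies to the subgroup of rationally slice knots. ∎

## 7. An example

For $4_1$ itself, the square is acyclic for both $\delta_1$ and $D$. Thus $\psi(4_1)=0$, as it must be for a knot of order two.

The $(3,1)$-cable $K_1$ has $15$ generators: $x$, and summands of ranks $4$, $6$ and $4$. After a change of basis, $x$ and the middle summand form the path
$$x\xrightarrow{\,1+\iota\,}z\xleftarrow{\,\delta_2\,}e+\bar e\xleftarrow{\,D\,}f+\bar f\xrightarrow{\,\delta_1\,}g+\bar e\xleftarrow{\,D\,}\bar f\xrightarrow{\,\delta_1\,}\bar e.$$
The only arrow of nonzero degree is $\delta_2$, and the path crosses it backwards. So $\psi(K_1)=-\varepsilon_2$. In particular, $K_1$ is not concordant to $mK$ for any knot $K$ and any $m\geq2$.
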